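\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\advance\textwidth30mm \advance\hoffset-15mm
\advance\textheight30mm \advance\voffset-15mm
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{probA}{Problem~A}
\newtheorem*{probB}{Problem~B}
\newtheorem*{probC}{Problem~C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Logan's problem for the explicit formula]{Logan's problem for the explicit formula and a magic function for the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the archimedean part $W$ of the Riemann--Weil explicit formula, a functional defined by the gamma factor and the pole of $\zeta(s)$ alone. We construct a nonnegative even function whose zeros are the points $\pm\log n$, $n\ge2$, and whose Fourier transform is $\Xi(t)^2$ times a positive function. It follows that $W$ has at most one representation by a positive measure of ``zeros'' and a positive measure of ``primes'', namely the explicit formula itself.

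We use this to solve three extremal problems for $W$. On the Riemann hypothesis, the Logan constant of $W$ equals the ordinate $14.1347\ldots$ of the first zero, the dual Logan constant equals $\log2$, and the Odlyzko--Serre discriminant bound in degree one is exactly $1$. Each of these equalities also implies the hypothesis. The function comes from a biharmonic Poincar\'e series on the hyperbolic plane, and its signs are found by the maximum principle, without numerical computation.
\end{abstract}

\section{Introduction}

This paper is about extremal problems in which the signs of a function and of its Fourier transform are restricted simultaneously. An exact solution of such a problem usually rests on two objects. One is a summation formula with positive weights. The other is a function with the prescribed signs that vanishes at the nodes of the formula, often called a magic function.

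Much of the interest in these problems comes from number theory, where the summation formula at hand is the explicit formula and the nodes are the primes and the zeros of $\zeta(s)$. We show that this formula has a magic function. As a result, the primes and the zeros are the unique solution of a linear program in which neither of them appears.

\subsection*{Historical background}
Logan \cite{Lo83} found how early a positive definite function of given exponential type can change sign for the last time. Gorbachev, Ivanov and Tikhonov solved this problem, with additional moment conditions, for the Hankel and Dunkl transforms \cite{GIT20} and then for the Jacobi transform \cite{GIT21}. In the last case the spectral measure is a quotient of gamma functions, the summation formula is the Gauss quadrature for this measure, and the answer is one of its nodes.

When neither side is compactly supported, exact solutions are rare. The Cohn--Elkies bound \cite{CE03} is sharp in dimensions $8$ and $24$ by the work of Viazovska \cite{Vi17} and of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV17}. A computer-assisted certificate in dimension $2$ appeared recently \cite{OA26}. The sign uncertainty problem of Bourgain, Clozel and Kahane \cite{BCK10} was solved in dimension $12$ by Cohn and Gon\c calves \cite{CG19}. The summation formulas in these examples come from lattices or modular forms.

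The analogous linear program for the explicit formula goes back to the discriminant bounds of Odlyzko, Serre and Poitou \cite{Od90,Se75,Po77}. One takes a nonnegative test function with nonnegative Fourier transform and discards the sums over zeros and over prime ideals. In small degrees the resulting bounds are remarkably close to the truth. The best choice of the test function is raised as an open problem in the survey \cite{Od90}, and we know of no degree in which the optimal bound has been determined. A problem of Logan's type for the explicit formula was used to study the lowest zero of $L$-functions in \cite{Mi02,Bo15}.

Two further lines of work are close to ours. Weil's positivity criterion \cite{We52} involves the primes, and its archimedean part is known to be positive for test functions of small support \cite{Yo92,CC21}. Bondarenko, Radchenko and Seip \cite{BRS23} proved an interpolation formula with nodes at the zeta zeros and at the points $\frac12\log n$. That formula concerns values only and gives no control of signs.

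\subsection*{Extremal problems for the explicit formula}
Test functions are even and real on $\R$. A small letter and the corresponding capital denote a Fourier pair:
\[
f(t)=\int_\R F(x)e^{itx}\,dx,\qquad F(x)=\frac1{2\pi}\int_\R f(t)e^{-itx}\,dt .
\]
Put
\[
W(f)=f\Bigl(\frac i2\Bigr)+f\Bigl(-\frac i2\Bigr)+\frac1{2\pi}\int_\R f(t)\Bigl(\Re\frac{\Gamma'}{\Gamma}\Bigl(\frac14+\frac{it}2\Bigr)-\log\pi\Bigr)dt .
\]
Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$ and $\Xi(t)=\xi(\frac12+it)$. The explicit formula states that
\begin{equation}\label{EF}
W(f)=\sum_{\gamma}f(\gamma)+2\sum_{n\ge2}\frac{\Lambda(n)}{\sqrt n}\,F(\log n),
\end{equation}
where $\gamma$ runs over the complex zeros of $\Xi$ with multiplicity and $\Lambda$ is the von Mangoldt function. It holds if, for some $\delta>0$, $f$ is holomorphic and $O((1+|t|)^{-1-\delta})$ in the strip $|\Im t|<\frac12+\delta$; see \cite{We52} or \cite[(1.1)]{BRS23}. The Riemann hypothesis (RH) says that every $\gamma$ is real. We write $\gamma_1=14.1347\ldots$ for the least positive zero and set
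\[
\mu_\zeta=\sum_{\gamma\in\R}\delta_\gamma,\qquad
\nu_\zeta=\sum_{n\ge2}\frac{\Lambda(n)}{\sqrt n}\,(\delta_{\log n}+\delta_{-\log n}).
\]

Let $\E^\tau$ be the class of even entire functions of exponential type at most $\tau$ that are real and $O(t^{-2})$ on $\R$, and let $\E=\bigcup_{\tau>0}\E^\tau$. A function $f\in\E$ is positive definite if and only if $F\ge0$. Define
\[
\lambda(f)=\sup\{t>0\colon f(t)<0\},
\]
with $\lambda(f)=0$ if $f\ge0$. Logan's problem for $W$ and its dual are the following.

\begin{probA}
Find $L=\inf\{\lambda(f)\colon f\in\E,\ F\ge0,\ W(f)<0\}$.
\end{probA}

\begin{probB}
Find $L^*=\inf\{\lambda(F)\colon f\in\E,\ f\ge0,\ W(f)<0\}$.
\end{probB}

The third problem asks for the best Odlyzko--Serre bound for the discriminant in degree one.

\begin{probC}
Find $D=\sup_{\tau>0}D(\tau)$, where
\[
D(\tau)=\sup\{e^{-W(f)}\colon f\in\E^\tau,\ f\ge0,\ F\ge0,\ F(0)=1\}.
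\]
\end{probC}

On RH, formula \eqref{EF} gives at once $L\ge\gamma_1$, $L^*\ge\log2$ and $D\le1$. The question is whether anything is lost in these inequalities.

\subsection*{The main results}
Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line. The first two theorems assume nothing about the zeros of $\zeta$.

\begin{thm}\label{thm-magic}
There is an even function $F_*\in C^\infty(\R)$ with the following properties.

\textup{(i)} $|F_*^{(k)}(x)|\le C_k\exp(-ce^{|x|/2})$ for $k=0,1,\dots$

\textup{(ii)} $F_*\ge0$, and $F_*(x)=0$ if and only if $|x|=\log n$ for an integer $n\ge2$.

\textup{(iii)} $f_*(t)=\Xi(t)^2E(t)$, where $E$ is entire and $E(t)>0$ for all real $t$.

In particular, $W(f_*)=0$.
\end{thm}

\begin{thm}\label{thm-unique}
Let $0<q\le1$, and let $\mu$, $\nu$ be even nonnegative Radon measures on $\R$. Suppose that
\begin{equation}\label{fake}
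W(f)+F(0)\log q=\int f\,d\mu+\int F\,d\nu
\end{equation}
for all even $F\in C_c^\infty(\R)$, the integrals being absolutely convergent. Then $q=1$, $\mu=\mu_\zeta$, $\nu=\nu_\zeta$, and RH holds.
\end{thm}

The number $q$ plays the role of the conductor. Theorem~\ref{thm-unique} is a converse theorem in which positivity is the only hypothesis. The measures need not be discrete and the zeros may have arbitrary real weights, so there need not be any meromorphic $L$-function behind \eqref{fake}.

\begin{thm}\label{thm-logan}
If RH holds, then
\[
L=\gamma_1,\qquad L^*=\log2,\qquad D=1,
\]
and $1-C\exp(-ce^{\tau/2})\le D(\tau)\le1$ for $\tau\ge2$. If RH fails, then $L=L^*=0$ and $D>1$.
\end{thm}

\begin{rem}
A proof of RH was recently announced by Alp\"oge; see the accounts \cite{Ho26,AC26}. None of our arguments uses it. Together with it, Theorem~\ref{thm-logan} gives the three constants unconditionally, and Theorem~\ref{thm-unique} says that \eqref{fake} has exactly one solution with $q\le1$. We make no claim about the discriminant bounds in degree two or higher.
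\end{rem}

\begin{rem}
By Gauss's integral for $\Gamma'/\Gamma$, the inequality $W(f)\ge0$ for a function with $F(0)=1$ reads
\[
\int_0^\infty\Bigl(4F(x)\cosh\frac x2+(1-F(x))\frac{e^{x/2}}{\sinh x}\Bigr)dx\ \ge\ \log8\pi+C_0+\frac\pi2,
\]
where $C_0$ is Euler's constant. Thus RH is equivalent to the validity of this inequality for all $f\in\E$ with $f\ge0$, $F\ge0$, $F(0)=1$. No primes occur in it, and the function $F_*/F_*(0)$ gives equality.
\end{rem}

The function of Theorem~\ref{thm-magic} has the form
\[
F_*(x)=e^{x/2}\sum_{n\ge1}d(n)g(ne^x),
\]
where $d(n)$ is the number of divisors of $n$. The divisor sum produces the factor $\zeta(s)^2$ on the Fourier side, and it preserves zeros of $g$ at the integers. To create those zeros we follow Viazovska's idea \cite{Vi17} of multiplying an integral transform of an automorphic object by a squared sine. Holomorphic modular forms do not produce the gamma factor $\Gamma(s/2)^2$ that is needed here. We use instead Poincar\'e series of Niebur's type \cite{Ni73}, and Green's formula takes the place of Cauchy's theorem, as in the theory of period functions \cite{LZ01}.

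\subsection*{Structure of the paper}
Section~\ref{sec-prelim} collects facts about test functions and harmonic analysis on the half-plane. In Section~\ref{sec-bih} we introduce the biharmonic automorphic function and determine its signs. Theorem~\ref{thm-magic} is proved in Section~\ref{sec-magic}. Section~\ref{sec-logan} contains the proofs of Theorems~\ref{thm-unique} and~\ref{thm-logan}, together with a description of all sign conditions that force $W(f)\ge0$. In Section~\ref{sec-quad} we show that positive quadrature formulas for $W$ of growing type converge to the zeros and the primes.

\section{Preliminaries}\label{sec-prelim}

\subsection*{Test functions}
Put
\[
F_0(x)=e^{-|x|},\qquad f_0(t)=\frac2{1+t^2},\qquad
\|f\|=\sup_\R\frac{|f|}{f_0}+\sup_\R\frac{|F|}{F_0}.
\]
Since $f(i/2)+f(-i/2)=2\int F(x)\cosh(x/2)\,dx$, we have
\begin{equation}\label{norm}
|W(f)|\le C\|f\|,\qquad \|f\|\le C\max_{k\le2}\,\sup_{x}e^{|x|}|F^{(k)}(x)|,
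\end{equation}
the second inequality for $F\in C^2$. Let $\mathcal A$ be the class of even $F\in C^\infty(\R)$ with $F^{(k)}(x)=o(e^{-|x|})$ for $k=0,1,2$. Formula \eqref{EF} holds for $F\in\mathcal A$. By the Phragm\'en--Lindel\"of principle it also holds for $f\in\E$.

\begin{lem}\label{lem-approx}
There are $f_j\in\E^j$, $j\ge1$, with $0\le F_j\le F_0$ and $\supp F_j\subset(-j,j)$, such that $F_j\to F_0$ locally uniformly, $f_j/f_0\to1$ uniformly on $\R$, and $W(f_j)\to W(f_0)$. Moreover, $f_j\ge cf_0$ for all $j$.
\end{lem}

\begin{proof}
Fix a nonnegative, even, positive definite $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$, and put $F_j(x)=F_0(x)\chi(x/j)$. Then $f_j(t)=\int f_0(t-s/j)k(s)\,ds$, where $k$ is a fixed rapidly decreasing probability density. The assertions about $f_j$ follow from
\[
(1+|s|+s^2)^{-1}\le\frac{f_0(t-s)}{f_0(t)}\le1+|s|+s^2 .
\]
The convergence of $W(f_j)$ follows by dominated convergence.
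\end{proof}

Let $0<\tau\le\infty$. A pair $(\mu,\nu)$ of even nonnegative Radon measures is a \emph{positive quadrature of type $\tau$} if
\begin{equation}\label{quad}
W(f)=\int f\,d\mu+\int F\,d\nu
\end{equation}
for all even $F\in C_c^\infty(-\tau,\tau)$, with absolutely convergent integrals.

\begin{lem}\label{lem-growth}
For a positive quadrature of type $\tau$ and $1\le j\le\tau$,
\begin{equation}\label{growth}
\int f_j\,d\mu+\int F_j\,d\nu\le W(f_j).
\end{equation}
If $\tau=\infty$, then \eqref{growth} holds also for $j=0$, and \eqref{quad} holds for all $F\in\mathcal A$.
\end{lem}

\begin{proof}
Convolve $F_j$ with $n\chi(nx)/\int\chi$. This multiplies $f_j$ by a factor that lies in $[0,1]$ on $\R$ and tends to $1$ as $n\to\infty$. Applying \eqref{quad} and Fatou's lemma, we get \eqref{growth}. If $\tau=\infty$, we let $j\to\infty$ and use Fatou's lemma again. Both sides of \eqref{quad} are then continuous in the norm $\|\cdot\|$. By \eqref{norm}, every $F\in\mathcal A$ is the limit in this norm of its smooth truncations.
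\end{proof}

\subsection*{Harmonic analysis on the half-plane}
Write $z=u+iv$ for a point of the upper half-plane $\HH$, and put
\[
L_k=\partial_u^2+\partial_v^2+\frac kv\,\partial_v,\qquad
(h|_kM)(z)=|cz+d|^{-k}h(Mz),\quad M=\begin{pmatrix}*&*\\c&d\end{pmatrix}\in PSL_2(\R).
\]
We have $v^{k/2+2}L_kh=\bigl(v^2(\partial_u^2+\partial_v^2)-\frac k2(\frac k2-1)\bigr)(v^{k/2}h)$. The invariance of the hyperbolic Laplacian therefore gives
\begin{equation}\label{cov}
L_k(h|_kM)=(L_kh)|_{k+4}M .
\end{equation}
The operators $L_k$ have no zeroth order term, so the maximum principle and Hopf's boundary lemma apply to them \cite[Ch.~3]{GT01}. The operator $L_1$ is the Laplacian on axially symmetric functions in $\R^3$.

Let $I_\nu$ and $K_\nu$ be the modified Bessel functions. For $y>0$ the function
\[
\kappa_y(z)=K_0(2\pi yv)\cos(2\pi yu)
\]
satisfies $L_1\kappa_y=0$. For $\Re s>0$,
\begin{equation}\label{mellin}
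\int_0^\infty\kappa_y(z)y^{s-1}\,dy=\frac14\pi^{-s}\Gamma\Bigl(\frac s2\Bigr)^2|z|^{-s}P_s\Bigl(\frac u{|z|}\Bigr),
\end{equation}
where $P_s(u)={}_2F_1(\frac s2,\frac{1-s}2;\frac12;u^2)$ is the solution of
\begin{equation}\label{legendre}
((1-u^2)P_s')'=s(1-s)P_s,\qquad P_s(0)=1,\quad P_s'(0)=0 .
\end{equation}
Indeed, the left side of \eqref{mellin} is annihilated by $L_1$, even in $u$, and homogeneous of degree $-s$. Its value at $z=i$ is the classical Mellin transform of $K_0$.

The function $P_s=P_{1-s}$ is a Jacobi function of imaginary argument. It is entire in $s$, and $P_s(u)=O(1+\log\frac1{1-u})$ on $[0,1)$, locally uniformly in $s$. Put $\eta(u)=-\frac12\log(1-u^2)$. By \eqref{legendre},
\begin{equation}\label{P0}
P_0=1,\qquad \partial_sP_s|_{s=0}=\eta .
\end{equation}

\begin{lem}\label{lem-convex}
Let $s=\frac12+it$, $t\in\R$. On $[0,1)$, $P_s$ is a convex function of the variable $\eta$. At $\eta=0$ it has value $1$ and slope $t^2+\frac14$.
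\end{lem}

\begin{proof}
The power series of $P_s$ in $u^2$ has positive coefficients, so $P_s$ increases on $[0,1)$. By \eqref{legendre},
\[
\frac{dP_s}{d\eta}=\frac{(1-u^2)P_s'(u)}u=\Bigl(t^2+\frac14\Bigr)\frac1u\int_0^uP_s ,
\]
and the mean value of an increasing function increases.
\end{proof}

\section{A biharmonic automorphic function}\label{sec-bih}

Consider the functions
\[
r_0=\bigl(I_0(2\pi v)-2\pi vK_1(2\pi v)\bigr)\sin2\pi u,\qquad
p_0=\frac{2\pi}v\,I_1(2\pi v)\sin2\pi u .
\]
Bessel's equation and the formulas $I_0'=I_1$, $(xK_1(x))'=-xK_0(x)$ give
\begin{equation}\label{seed}
L_3p_0=0,\qquad L_{-1}r_0=-2p_0,\qquad \frac{\partial_vr_0}v-p_0=4\pi^2K_0(2\pi v)\sin2\pi u .
\end{equation}
Let $G=PSL_2(\mathbb Z)$, and let $G_\infty$ be its subgroup of translations. Define
\[
r=\sum_{M\in G_\infty\backslash G}r_0|_{-1}M,\qquad
p=\sum_{M\in G_\infty\backslash G}p_0|_3M,\qquad
\phi=\frac{r_v}v-p .
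\]
Subscripts $u$ and $v$ denote partial derivatives.

\begin{lem}\label{lem-series}
The functions $r$, $p$, $\phi$ are smooth on $\HH$, odd in $u$, and $1$-periodic in $u$. They satisfy
\[
r(z)=|z|\,r(-1/z),\qquad p(z)=|z|^{-3}p(-1/z),
\]
\[
L_3p=0,\qquad L_{-1}r=-2p,\qquad L_1\phi=0 .
\]
As $v\to\infty$, the functions $r-r_0$, $p-p_0$, $\phi$ and each of their derivatives are $O(e^{-v})$.
\end{lem}

Note that $L_1r=2\phi$, so $r$ is biharmonic as a function in $\R^3$.

\begin{proof}
As $v\to0$ we have $r_0=O(v^2\log\frac1v)$ and $p_0=O(1)$. Hence $v^{-1/2}|r_0|+v^{3/2}|p_0|=O(v^{4/3})$ for bounded $v$. The series for $v^{-1/2}r$ and $v^{3/2}p$ are therefore locally dominated by the Eisenstein series $\sum(\Im Mz)^{4/3}$, and they converge locally uniformly. The same comparison shows that $r-r_0$ and $p-p_0$ grow at most polynomially as $v\to\infty$.

The transformation rules and periodicity hold by construction. Oddness holds because conjugation by $z\mapsto-\bar z$ permutes the cosets. By \eqref{cov} and \eqref{seed}, the equations for $p$ and $r$ hold in the sense of distributions, so $p$ and $r$ are smooth by elliptic regularity. Next,
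\[
L_1\Bigl(\frac{r_v}v\Bigr)=\frac1v\,\partial_vL_{-1}r=-\frac2v\,p_v=L_1p,
\]
which gives $L_1\phi=0$.

Expand $p-p_0$ and $r-r_0$ in Fourier sine series in $u$ and solve the resulting ordinary differential equations. Polynomial growth excludes the functions $I_\nu$, and we obtain
\begin{align*}
p-p_0&=\sum_{n\ge1}c_nv^{-1}K_1(2\pi nv)\sin2\pi nu,\\
r-r_0&=\sum_{n\ge1}\Bigl(d_nvK_1(2\pi nv)-\frac{c_n}{2\pi n}K_0(2\pi nv)\Bigr)\sin2\pi nu .
\end{align*}
Both series converge for every $v>0$, so $c_n,d_n=O(e^{\varepsilon n})$ for every $\varepsilon>0$. This proves the estimates for $p-p_0$ and $r-r_0$. The estimate for $\phi$ follows from them and the last identity in \eqref{seed}.
\end{proof}

Let
\[
\T=\{z\in\HH\colon 0<u<\tfrac12,\ |z|>1\}
\]
be half of the standard fundamental domain, and let $\T_V=\T\cap\{v<V\}$. By oddness and periodicity, $r$, $p$, $\phi$ vanish on the lines $u\in\frac12\mathbb Z$. The functions $r$ and $p$ vanish also on the unit circle, where $-1/z=-\bar z$.

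\begin{lem}\label{lem-pos}
The functions $p$, $r$, $\phi$ are positive in $\T$. Their derivatives $p_u$, $r_u$, $\phi_u$ are positive for $u=0$, $v>1$ and negative for $u=\frac12$, $v>\frac{\sqrt3}2$.
\end{lem}

\begin{proof}
We have $p=0$ on $\partial\T$. On the top side of $\T_V$ we have $p\ge-Ce^{-V}$, since $p_0\ge0$ there. Applying the maximum principle in $\T_V$ and letting $V\to\infty$, we get $p\ge0$ in $\T$. As $p\not\equiv0$, in fact $p>0$. Now $L_{-1}r<0$ in $\T$, and the same argument gives $r>0$.

On the open circular side of $\T$ we have $p=r=0$, and the gradient of $r$ is radial. Hence $\phi=r_v/v=\partial r/\partial|z|$ there, which is positive by Hopf's lemma. Since $\phi$ vanishes on the vertical sides and tends to $0$ as $v\to\infty$, the maximum principle gives $\phi>0$ in $\T$. The assertions about the derivatives follow from Hopf's lemma.
\end{proof}

We now move $\phi$ to the cusp at $1$. Put
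\begin{equation}\label{Theta-def}
\Theta(z)=|1-z|^{-1}\phi\Bigl(\frac1{1-z}\Bigr),\qquad
\Omega=\{z\in\HH\colon 0<u<1,\ |z|>1\}.
\end{equation}
By \eqref{cov}, $L_1\Theta=0$. The map $z\mapsto1/(1-z)$ sends the line $u=1$ to the line $u=0$, and the unit circle to the line $u=\frac12$. Therefore $\Theta$ vanishes on the line $u=1$ and on the unit circle. As $z\to1$ in $\overline\Omega$, we have $\Im\frac1{1-z}\asymp\frac1v$, so
\begin{equation}\label{cusp}
|\Theta|+|\nabla\Theta|=O(e^{-c/v}).
\end{equation}

\begin{lem}\label{lem-Theta}
We have
\begin{equation}\label{Theta}
\Theta=(1-u)^2\phi+2(1-u)r_u+r-vr_v-v^2p .
\end{equation}
The function $b(v)=-\Theta_u(1+iv)$ is positive for $v\ne1$ and satisfies
\begin{equation}\label{b}
b(v)=v^{-3}\phi_u(i/v),\qquad \Theta_u(iv)=\phi_u(iv)-b(v).
\end{equation}
\end{lem}

\begin{proof}
Let $z'=u'+iv'=-1/z$. Then $\partial z/\partial v'=iz^2=-2uv+i(u^2-v^2)$. Differentiating $r(z')=|z'|\,r(z)$ in $v'$, we find
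\[
\frac{r_v(z')}{v'}=|z|\Bigl(r-2ur_u+(u^2-v^2)\frac{r_v}v\Bigr),
\]
where the right side is taken at $z$. Since $p(z')=|z|^3p(z)$, it follows that
\[
|z|^{-1}\phi(-1/z)=u^2\phi-2ur_u+r-vr_v-v^2p .
\]
Replacing $z$ by $z-1$ and using periodicity, we obtain \eqref{Theta}.

Differentiate \eqref{Theta} at $u=1$ and use $r_{uv}=v(\phi_u+p_u)$. This gives
\[
b(v)=(r_u+vr_{uv}+v^2p_u)(iv)=\bigl(r_u+v^2(\phi_u+2p_u)\bigr)(iv).
\]
By Lemma~\ref{lem-pos}, $b(v)>0$ for $v>1$. Differentiating \eqref{Theta} at $u=0$, where $\phi=r_{uu}=0$, gives the second identity in \eqref{b}. The first identity follows by differentiating \eqref{Theta-def} at $u=1$. Together with Lemma~\ref{lem-pos}, it shows that $b(v)>0$ for $v<1$.
\end{proof}

It remains to study the normal derivative of $\Theta$ on the unit circle,
\[
a(u)=\frac{\partial\Theta}{\partial|z|}\bigl(u+i\sqrt{1-u^2}\bigr),\qquad 0\le u<1 .
\]

\begin{lem}\label{lem-nodal}
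There is $u_0\in[0,\frac12]$ such that $a\ge0$ on $(0,u_0)$, $a\le0$ on $(u_0,\frac12)$, and $a\ge0$ on $(\frac12,1)$.
\end{lem}

\begin{proof}
Let $|z|=1$ and $\frac12<u<1$. Then $1/(1-z)$ lies on the side $u=\frac12$, $v>\frac{\sqrt3}2$ of $\T$. Nearby points outside the unit circle are mapped into $\T$, where $\phi>0$. Hence $a(u)\ge0$.

For the interval $(0,\frac12)$ we examine $\Theta$ on $\partial\T_V$ with $V$ large. By \eqref{Theta} and Lemma~\ref{lem-pos}, $\Theta=2r_u\ge0$ on the left side and $\Theta=r_u\le0$ on the right side. On the top side, Lemma~\ref{lem-series} gives
\[
\frac{\Theta(u+iV)}{I_0(2\pi V)}=4\pi(1-u)\cos2\pi u-\Bigl(\frac{4\pi VI_1(2\pi V)}{I_0(2\pi V)}-1\Bigr)\sin2\pi u+o(1)
\]
in $C^1[0,\frac12]$. The expression in parentheses tends to $+\infty$. So for large $V$ this function is positive at $0$, strictly decreasing on $[0,\frac18]$, and negative on $[\frac18,\frac12]$. Thus $\partial\T_V$, traversed counterclockwise, consists of the circular side, on which $\Theta=0$, then an arc $J_-$ on which $\Theta\le0$, and then an arc $J_+$ on which $\Theta\ge0$.

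Suppose that $a(u_1)<0<a(u_2)$ for some $0<u_1<u_2<\frac12$. Let $z_1$, $z_2$ be the corresponding points of the circle. A short radial segment starting at $z_2$ lies, apart from $z_2$, in one component of $\{z\in\T_V\colon\Theta(z)>0\}$. By the maximum principle, $\Theta$ is positive at some boundary point $z_+$ of this component, and necessarily $z_+\in J_+$. Hence $z_2$ and $z_+$ are joined by a path in $\T_V$ along which $\Theta>0$. Likewise, $z_1$ is joined to a point $z_-\in J_-$ by a path along which $\Theta<0$.

The points $z_1,z_2,z_-,z_+$ lie on $\partial\T_V$ in this cyclic order, so the two paths meet. This is a contradiction. We may therefore take for $u_0$ the infimum of the points of $(0,\frac12)$ at which $a<0$, or $u_0=\frac12$ if there are none.
\end{proof}

\section{Proof of Theorem~\ref{thm-magic}}\label{sec-magic}

Put $\beta(v)=\phi_u(iv)$ for $v\ge1$ and $\beta(v)=b(v)$ for $v\le1$. By Lemma~\ref{lem-pos} and \eqref{b},
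\begin{equation}\label{beta}
\beta(v)>0\quad(v\ne1),\qquad \beta(1/v)=v^3\beta(v).
\end{equation}
Define a signed measure $\omega$ on $\HH$ by
\[
\int h\,d\omega=\int_0^\infty h(iv)\beta(v)v\,dv+\int_0^1h\bigl(u+i\sqrt{1-u^2}\bigr)a(u)\,du .
\]
Lemma~\ref{lem-series} and \eqref{cusp} show that, for some $c>0$,
\begin{equation}\label{omega}
\int e^{c(v+1/v)}\,d|\omega|<\infty .
\end{equation}
We set
\[
g(y)=\int\kappa_y\,d\omega\quad(y>0),\qquad
F_*(x)=e^{x/2}\sum_{n\ge1}d(n)g(ne^x).
\]

On the support of $\omega$ we have $|u|\le1$, so
\[
|(y\partial_y)^k\kappa_y|\le C_k(1+y)^k(1+|\log yv|)e^{-\pi yv}.
\]
Combining this with \eqref{omega} and the inequality $yv+1/v\ge2\sqrt y$, we obtain
\begin{equation}\label{gdecay}
|(y\partial_y)^kg(y)|\le C_k(1+|\log y|)e^{-c\sqrt y},\qquad y>0 .
\end{equation}
The rest of the proof consists of four steps.

\subsection*{Green's formula and the zeros of $g$}
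Let $L_1h=0$ on $\HH$ and $h_u(iv)=0$. Assume that $h$ and $\nabla h$ grow at most polynomially in $1/v$ as $z\to1$. The vector field $v(h\nabla\Theta-\Theta\nabla h)$ is divergence free, so its flux through the boundary of $\Omega\cap\{v<V\}$ is zero. The cusp at $1$ contributes nothing, by \eqref{cusp}.

We use the inward normal. On the right side, $\Theta=0$ and the normal derivative of $\Theta$ is $b$. On the left side, the normal derivatives of $h$ and $\Theta$ are $0$ and $\phi_u-b$. On the circle, $\Theta=0$ and $v\,|dz|=du$. Hence
\begin{multline*}
\int_0^Vb(v)h(1+iv)v\,dv+\int_1^V(\phi_u(iv)-b(v))h(iv)v\,dv\\
+\int_0^1a(u)h\bigl(u+i\sqrt{1-u^2}\bigr)du=V\int_0^1(h\Theta_v-\Theta h_v)(u+iV)\,du .
\end{multline*}
By the definition of $\omega$, this can be written as
\begin{equation}\label{green}
\int_{v<V}h\,d\omega=\int_0^Vb(v)\bigl(h(iv)-h(1+iv)\bigr)v\,dv+V\int_0^1(h\Theta_v-\Theta h_v)(u+iV)\,du .
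\end{equation}

Take $h=\kappa_y$ with $y>1$. By \eqref{Theta} and Lemma~\ref{lem-series}, $b$, $\Theta$ and $\Theta_v$ are $O(v^Ce^{2\pi v})$ as $v\to\infty$. So the last term in \eqref{green} tends to $0$, and
\begin{equation}\label{sin}
g(y)=2\sin^2(\pi y)\int_0^\infty b(v)K_0(2\pi yv)v\,dv,\qquad y>1 .
\end{equation}
The integral is positive by Lemma~\ref{lem-Theta}.

\subsection*{Two vanishing moments}
Take $h=1$ or $h=\log v$ in \eqref{green}. The first term on the right vanishes. The second equals $V(hm'-mh')(V)$, where $m(v)=\int_0^1\Theta(u+iv)\,du$.

The functions $r$, $r_v$, $p$ have mean value zero in $u$. Also $\int_0^1(1-u)r_u\,du=\int_0^1r\,du=0$. Thus \eqref{Theta} gives
\[
m(v)=\int_0^1(1-u)^2\phi(u+iv)\,du ,
\]
and both $m$ and $m'$ are $O(e^{-v})$. Consequently $\int d\omega=\int\log v\,d\omega=0$. By \eqref{beta}, these two identities read
\begin{equation}\label{moments}
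\int_0^1a\,du=-\int_1^\infty\beta(v)(1+v)\,dv<0,\qquad
\int_0^1a\eta\,du=\int_1^\infty\beta(v)(v-1)\log v\,dv>0 .
\end{equation}

\subsection*{The Mellin transform of $g$}
By \eqref{mellin}, \eqref{beta} and Fubini's theorem, for $\Re s>0$,
\[
\tilde g(s):=\int_0^\infty g(y)y^{s-1}\,dy=\frac14\pi^{-s}\Gamma\Bigl(\frac s2\Bigr)^2H(s),
\]
where
\[
H(s)=\int_1^\infty\beta(v)(v^s+v^{1-s})\,dv+\int_0^1a(u)P_s(u)\,du .
\]
The function $H$ is entire, and $H(s)=H(1-s)$. By \eqref{P0} and \eqref{moments}, $H(0)=H'(0)=0$. Therefore $H(s)/(s(1-s))^2$ is entire.

We claim that $H(s)>0$ for $s=\frac12+it$, $t\in\R$. Put $Q=t^2+\frac14$. Let $c_0+c_1\eta$ be the affine function of $\eta$ that agrees with $P_s$ at $u=u_0$ and $u=\frac12$; if $u_0=\frac12$, take the tangent. By Lemma~\ref{lem-convex}, $c_0\le1$ and $c_1\ge Q$. Moreover, $P_s-c_0-c_1\eta$ is nonpositive on $[u_0,\frac12]$ and nonnegative elsewhere on $[0,1)$. By Lemma~\ref{lem-nodal}, its product with $a$ is nonnegative. Using the signs in \eqref{moments}, we get
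\[
\int_0^1aP_s\,du\ge c_0\int_0^1a\,du+c_1\int_0^1a\eta\,du\ge\int_0^1a\,du+Q\int_0^1a\eta\,du .
\]
Substitute \eqref{moments} and write $v=e^{2l}$. Then
\[
H(s)\ge2\int_1^\infty\beta(v)\sqrt v\,\bigl(\cos2tl-\cosh l+2Ql\sinh l\bigr)\,dv .
\]
Since $\cos2tl\ge1-2t^2l^2\ge1-2t^2l\sinh l$, the expression in parentheses is at least
\[
1-\cosh l+\frac l2\sinh l=\Bigl(\frac l2-\tanh\frac l2\Bigr)\sinh l>0,\qquad l>0 .
\]
This proves the claim.

\subsection*{Properties of $F_*$}
For $\Re s>1$,
\[
\Phi(s):=\int_\R F_*(x)e^{(s-1/2)x}\,dx=\zeta(s)^2\tilde g(s)=\xi(s)^2\frac{H(s)}{s^2(1-s)^2}.
\]
The right side is entire and invariant under $s\mapsto1-s$. By \eqref{gdecay} and integration by parts, $\tilde g(s)$ decreases faster than any power of $|s|$ in the strip $\frac12\le\Re s\le2$. Since $\zeta$ grows polynomially there, the same is true of $\Phi$. We apply Mellin inversion on the line $\Re s=2$ and move the line to $\Re s=\frac12$. This gives
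\[
F_*(x)=\frac1{2\pi}\int_\R\Phi\Bigl(\frac12+it\Bigr)e^{-itx}\,dt .
\]
Hence $F_*$ is even, and (iii) holds with $E(t)=H(\frac12+it)/(t^2+\frac14)^2$.

Estimate (i) follows from \eqref{gdecay} for $x\ge0$, and from evenness for $x\le0$. For $x>0$, formula \eqref{sin} shows that every term in the series for $F_*(x)$ is nonnegative. The first term is positive unless $e^x$ is an integer, in which case all terms vanish. Finally, $F_*(0)=\frac1{2\pi}\int f_*\,dt>0$. This proves (ii).

By (ii) and (iii), every term on the right side of \eqref{EF} vanishes for $f=f_*$. Thus $W(f_*)=0$.\qed

\section{Uniqueness of the explicit formula and Logan's problem}\label{sec-logan}

\begin{proof}[Proof of Theorem~\ref{thm-unique}]
Put $\nu'=\nu+\log(1/q)\,\delta_0$. Then $(\mu,\nu')$ is a positive quadrature of type $\infty$. By Lemma~\ref{lem-growth}, it satisfies \eqref{quad} for all $F\in\mathcal A$.

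\subsection*{The supports}
Since $F_*\in\mathcal A$,
\[
\int f_*\,d\mu+\int F_*\,d\nu'=W(f_*)=0 .
\]
By Theorem~\ref{thm-magic}, $\mu$ is carried by the real zeros of $\Xi$, and $\nu'$ is carried by the points $\pm\log m$, $m\ge2$. In particular $\nu'(\{0\})=0$, so $q=1$ and
\[
\nu=\sum_{m\ge2}\frac{w_m}{\sqrt m}\,(\delta_{\log m}+\delta_{-\log m}).
\]

\subsection*{The weights of the primes}
Here we use Poisson summation, in the spirit of Hamburger's theorem \cite{Ha21}. Fix an integer $N\ge1$ and a real function $\theta\in C_c^\infty(-\frac12,\frac12)$ with $\theta(0)=1$. Put
\[
h_1(y)=\theta(|y|-N)-\theta(|y|-N-1),\qquad
h(y)=h_1(y)+\int_\R h_1(y')e^{-2\pi iyy'}\,dy' .
\]
The integral vanishes for every integer $y$. Thus $h(N)=1$, $h(N+1)=-1$, and $h$ vanishes at all other nonnegative integers. Moreover, $h$ is a real even Schwartz function equal to its own Fourier transform with kernel $e^{-2\pi iyy'}$.

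By Poisson summation, the function
\[
F(x)=e^{x/2}\sum_{n\ge1}h(ne^x)
\]
is even. With all its derivatives, it therefore decreases faster than any exponential, and $F\in\mathcal A$. For $s=\frac12+it$ we have
\[
f(t)=\zeta(s)\int_0^\infty h(y)y^{s-1}\,dy,
\]
first for $\Re s>1$ and then for $\Re s>0$ by analytic continuation. So $f$ vanishes at all zeros of $\Xi$.

Comparing \eqref{quad} with \eqref{EF}, we get $\int F\,d\nu=\int F\,d\nu_\zeta$. This says that $e_N=e_{N+1}$, where
\[
e_N=\sum_{m\mid N,\ m\ge2}(w_m-\Lambda(m)).
\]
Since $e_1=0$, all $e_N$ vanish. By induction $w_m=\Lambda(m)$, that is, $\nu=\nu_\zeta$.

\subsection*{The weights of the zeros}
We now know that $\int f\,d\mu=\sum_\gamma f(\gamma)$ for all $F\in\mathcal A$. Take $f(t)=e^{-\varepsilon t^2}/(\sigma^2+t^2)$ with $\sigma>1$, and let $\varepsilon\to0$. By dominated convergence,
\[
\int\frac{d\mu(t)}{\sigma^2+t^2}=\sum_\gamma\frac1{\sigma^2+\gamma^2}.
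\]
Both sides extend meromorphically to all complex $\sigma$, and the poles of the left side are purely imaginary. Comparing poles and residues, we see that every $\gamma$ is real and $\mu=\mu_\zeta$.
\end{proof}

By duality, Theorem~\ref{thm-unique} determines all sign conditions under which $W$ is nonnegative.

\begin{thm}\label{thm-sign}
Let $A,B\subset\R$ be closed sets symmetric about the origin. The following statements are equivalent.

\textup{(a)} $W(f)\ge0$ for every $f\in\E$ such that $f\ge0$ on $A$ and $F\ge0$ on $B$.

\textup{(b)} RH holds, $A$ contains all zeros of $\Xi$, and $B$ contains the logarithms of all prime powers.
\end{thm}

\begin{proof}
Formula \eqref{EF} shows that (b) implies (a). Assume (a).

We first extend (a) to the space $X=\E+\R f_0$. Let $f\in\E$ and $\alpha\in\R$ be such that $f+\alpha f_0\ge0$ on $A$ and $F+\alpha F_0\ge0$ on $B$. Fix $\varepsilon>0$. By Lemma~\ref{lem-approx}, for large $j$,
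\[
(\alpha+\varepsilon)f_j\ge\alpha f_0\ \text{ on }\R,\qquad
(\alpha+\varepsilon)F_j\ge\alpha F_0\ \text{ on }\supp F .
\]
If $B$ has a point outside $\supp F$, then $\alpha\ge0$, and $(\alpha+\varepsilon)F_j\ge0$ everywhere. In all cases (a) applies to $f+(\alpha+\varepsilon)f_j$. Letting $j\to\infty$ and then $\varepsilon\to0$, we obtain $W(f+\alpha f_0)\ge0$.

Let $Y$ be the disjoint union of $A$ and $B$. Map $f\in X$ to the function $Jf\in C_b(Y)$ that equals $f/f_0$ on $A$ and $F/F_0$ on $B$. We have shown that $Jf\ge0$ implies $W(f)\ge0$. So $W$ defines a positive functional on the subspace $JX$, which contains $Jf_0=1$. By the Hahn--Banach theorem it extends to a positive functional on $C_b(Y)$. The restriction of this functional to $C_0(Y)$ is given by a finite nonnegative measure.

If $F\in C_c^\infty(\R)$ is even, then $Jf\in C_0(Y)$. Dividing the two parts of the measure by $f_0$ and $F_0$ and symmetrizing, we obtain a positive quadrature $(\mu,\nu)$ of type $\infty$ with $\supp\mu\subset A$ and $\supp\nu\subset B$. Theorem~\ref{thm-unique} now gives (b).
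\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-logan}]
Suppose that RH fails. Theorem~\ref{thm-sign} with $A=B=\R$ gives $f\in\E$ with $f\ge0$, $F\ge0$ and $W(f)<0$. Here $F(0)>0$, since $f\not\equiv0$. Hence $L=L^*=0$ and $D>1$.

Suppose that RH holds. Apply Theorem~\ref{thm-sign} with $A=\{|t|\ge R\}$ and $B=\R$. It shows that Problem~A has an admissible function with $\lambda(f)\le R$ if and only if $R>\gamma_1$. Thus $L=\gamma_1$. The choice $A=\R$, $B=\{|x|\ge R\}$ gives $L^*=\log2$ in the same way. The inequality $D(\tau)\le1$ follows from \eqref{EF}.

It remains to bound $D(\tau)$ from below. For $\tau\ge2$, choose an even cutoff $\theta_\tau\in C_c^\infty(-\tau,\tau)$ with $0\le\theta_\tau\le1$ and $\theta_\tau=1$ on $[-\tau+1,\tau-1]$. We may assume that its first two derivatives are bounded uniformly in $\tau$. Put $F^\tau=\theta_\tau F_*$. By Theorem~\ref{thm-magic}(i) and \eqref{norm},
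\begin{equation}\label{trunc}
\|f^\tau-f_*\|\le\varepsilon_\tau,\qquad |W(f^\tau)|\le C\varepsilon_\tau,\qquad
\varepsilon_\tau=C\exp(-ce^{\tau/2}).
\end{equation}
Choose $K$ with $Kf_1\ge f_0$, and let $f=f^\tau+K\varepsilon_\tau f_1\in\E^\tau$. Then
\[
f\ge f_*\ge0,\qquad F\ge0,\qquad F(0)\ge F_*(0),\qquad W(f)\le C\varepsilon_\tau .
\]
Dividing $f$ by $F(0)$, we obtain $D(\tau)\ge1-C\varepsilon_\tau$. In particular, $D=1$.
\end{proof}

\section{Positive quadrature formulas of finite type}\label{sec-quad}

The positive quadratures of type $\tau<\infty$ play for $W$ the part that the Gauss formula plays in \cite{GIT20,GIT21}. Their definition involves only the gamma function. We show that their nodes are nevertheless forced towards the zeros and the primes, and that the mass lying away from the zeros of $f_*$ and $F_*$ is locally doubly exponentially small.

\begin{thm}\label{thm-quad}
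Every positive quadrature $(\mu,\nu)$ of type $\tau\ge2$ satisfies
\begin{equation}\label{stab}
\int\Xi(t)^2E(t)\,d\mu(t)+\int_{|x|\le\tau-1}F_*(x)\,d\nu(x)\le C\exp(-ce^{\tau/2}).
\end{equation}
If $(\mu_k,\nu_k)$ are positive quadratures of types $\tau_k\to\infty$, then RH holds, and $\mu_k\to\mu_\zeta$, $\nu_k\to\nu_\zeta$ vaguely.
\end{thm}

\begin{proof}
By \eqref{growth} with $j=1$, we have $\int f_0\,d\mu\le C$. Apply \eqref{quad} to the function $F^\tau$ from \eqref{trunc}. Since $f_*\le f^\tau+\varepsilon_\tau f_0$,
\[
\int f_*\,d\mu+\int\theta_\tau F_*\,d\nu\le W(f^\tau)+\varepsilon_\tau\int f_0\,d\mu\le C\varepsilon_\tau .
\]
This proves \eqref{stab}.

By \eqref{growth}, the integrals $\int f_0\,d\mu_k$ are bounded for large $k$, and so are the masses that the $\nu_k$ give to any fixed compact set. Hence every subsequence has a further subsequence that converges vaguely to a pair $(\mu,\nu)$, with $\int f_0\,d\mu<\infty$. If $F\in C_c^\infty(\R)$, then $f=o(f_0)$ at infinity, so \eqref{quad} passes to the limit. Thus $(\mu,\nu)$ is a positive quadrature of type $\infty$. By Theorem~\ref{thm-unique}, RH holds and $(\mu,\nu)=(\mu_\zeta,\nu_\zeta)$. Since the limit does not depend on the subsequence, the whole sequence converges.
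\end{proof}

\end{document}
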